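# Dynamic Edge Colouring with Δ + polylog n Colours in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomised algorithm that maintains a proper edge colouring with $\Delta+\operatorname{poly}(\log n)$ colours under edge insertions and deletions, in any simple graph of maximum degree at most $\Delta$. Its expected amortized update time against an oblivious adversary is $\operatorname{poly}(\log n)$.

On general graphs, previous algorithms with this update time needed $\Delta/\operatorname{poly}(\log n)$ extra colours. That many are unavoidable for an algorithm that must be able to extend an arbitrary colouring. Christiansen, Rotenberg and Vlieghe asked whether $\Delta+O(\Delta^{1-\gamma})$ colours can be maintained in polylogarithmic time for some constant $\gamma>0$. We show that this is possible for every $\gamma<1$.

## 1 Introduction and related work

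A simple graph of maximum degree $\Delta$ needs at least $\Delta$ colours on its edges, and $\Delta+1$ suffice [29]. In the static setting, near-linear time is enough for $\Delta+O(\log n)$ colours [2], and even for $\Delta+1$ [3].

The dynamic setting lags far behind. A greedy algorithm maintains $2\Delta-1$ colours [8]. A series of works maintains $(1+\epsilon)\Delta$ colours [18, 14, 10, 15], most recently in expected time $\operatorname{poly}(1/\epsilon)$ by Ghaffari and Peng [19]. With polylogarithmic time, these algorithms use $\Delta/\operatorname{poly}(\log n)$ extra colours.

Chang, He, Li, Pettie and Uitto [13] identified the obstacle. Some partial $(\Delta+c)$-colourings cannot be extended by one edge without recolouring $\Omega(\frac{\Delta}{c}\log\frac{cn}{\Delta})$ edges (see also [26]). A faster algorithm must keep its colouring away from such states.

Christiansen, Rotenberg and Vlieghe [16], and independently Bhattacharya, Costa, Panski and Solomon [9], do so in sparse graphs. They maintain $\Delta+O(\alpha)$ colours, where $\alpha$ is the arboricity. The main question left open in [16] is whether general graphs admit $\Delta+O(\Delta^{1-\gamma})$ colours in polylogarithmic time.

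**Our contribution.** We reduce the number of extra colours to a polylogarithm.

**Theorem 1.** *There are a constant $C$ and a randomised algorithm that, given $n$ and $\Delta$, explicitly maintains a proper $(\Delta+O(\log^Cn))$-edge colouring of a fully dynamic simple $n$-vertex graph of maximum degree at most $\Delta$. On any sequence of $T$ updates fixed in advance, its expected total time, including initialisation, is $O((n\Delta+T)\log^Cn)$.*

**Corollary 2.** *For every constant $\gamma\in(0,1)$, a $(\Delta+O(\Delta^{1-\gamma}))$-edge colouring can be maintained in expected total time $(n\Delta+T)\operatorname{poly}(\log n)$.*

*Proof.* If $\Delta^{1-\gamma}\ge\log^Cn$, use Theorem 1. Otherwise $\Delta$ is polylogarithmic, and [14] maintains $\Delta+1$ colours in time $\operatorname{poly}(\Delta,\log n)$ per update. ∎

| Palette size | Update time | Notes | Reference |
|---|---|---|---|
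| $2\Delta-1$ | $O(\log\Delta)$ | deterministic | [8] |
| $(1+\epsilon)\Delta$ | $\operatorname{poly}(\log n,1/\epsilon)$ | randomised | [14] |
| $(1+\epsilon)\Delta$ | $\operatorname{poly}(1/\epsilon)$ | randomised, $\Delta=\tilde\Omega(\epsilon^{-2})$ | [19] |
| $\Delta+O(\alpha)$ | $\operatorname{poly}(\log n)$ | deterministic, amortized | [16, 9] |
| $\Delta+\operatorname{poly}(\log n)$ | $\operatorname{poly}(\log n)$ | randomised, amortized | new |

*Table 1: Dynamic edge-colouring algorithms.*

We make the absorption method of extremal combinatorics dynamic. From that area we borrow the nibble [25, 28], nested random vertex sets [4], flexible templates [23], and the use of sorting networks as gadgets [22]. We also use the ideas of counting networks [1], prefix routing [24], local search for discrepancy in expanders [20], and the logarithmic method [6].

### 1.1 Notations

The main palette is $\mathbb Z_q$, where $q\in\{\Delta,\Delta+1\}$ is odd. A *port* is a pair $(v,c)$ of a vertex and a colour. An edge $uv$ of colour $c$ *covers* $(u,c)$ and $(v,c)$. A *hole* is an uncovered port, and a *defect* is a hole or an uncoloured edge. We write $\mathbf e_c$ for the unit vector of colour $c$.

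**Parameters.** Let $\phi$ be a small constant times $\log^{-3}n$, and let $\Lambda=\log^7n$. Let $\eta=\log^{-C_1}n$ for a large constant $C_1$. Ignoring rounding, put

$$\theta=\eta^3,\qquad P=\eta^{-14},\qquad \zeta=\eta^{30},\qquad t=\eta^{-32},\qquad 2^{i_1}=1/(\eta\theta\log^3n).$$

Let $\delta=\eta^{C_2}$ for a large constant $C_2$, and put

$$\delta_i=\delta\eta^{-100i}\ \ (0\le i\le8),\qquad \mu=\delta_5\log^4n/\theta,\qquad \varepsilon=\delta^{4/3},\qquad \lambda=\delta^4,\qquad \kappa=\lambda^2.$$

The notation $O^*(\cdot)$ hides a factor $\eta^{-O(1)}$ whose exponent does not depend on $C_2$. In particular $O^*(\delta^{3/2})\le\varepsilon$ and $O^*(\varepsilon)\le\delta$.

The letter $K$ denotes a polylogarithmic quantity that may depend on $\delta$ and may change between occurrences. We fix a polylogarithmic threshold $K_0$ much larger than every such $K$. We assume that $n$ is large and that $q$ exceeds a large power of $K_0$. Otherwise the greedy algorithm proves Theorem 1.

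**Probability.** "W.h.p." means with probability at least $1-n^{-c}$, for any desired constant $c$. Each such statement concerns one fixed time and one fixed object, and we use it polynomially often.

We use Chernoff's bound in the following form. A sum of independent terms in $[0,b]$ with mean $m$ equals $(1\pm\gamma)m\pm O(bu/\gamma)$, except with probability $2e^{-u}$. Its martingale version is used in the same way.

To bound a sum over *pairs* of independent objects, we take $O(\log n)$ bipartitions of the objects that together separate all pairs. For each bipartition we expose one side and then the other, applying Chernoff's bound both times. We call this *two-step exposure*.

### 1.2 Tools

A $\phi$-expander is a multigraph of conductance at least $\phi$. The graph $G\{S\}$ is $G[S]$ with loops added to preserve degrees.

* **Decomposition [27].** In time $\tilde O(m/\phi)$ one finds, w.h.p., a vertex partition in which every $G\{V_i\}$ is a $\phi$-expander and $O(\phi m\log^3m)$ edges cross. For our $\phi$, at most half of the edges cross.
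* **Pruning [27].** Under $k\le\phi m/10$ online deletions from a $\phi$-expander, one can maintain a growing set $Y$ of volume at most $8k/\phi$ such that the current $G\{V\setminus Y\}$ is a $\phi/6$-expander. The total time is $\tilde O(k/\phi^2)$.
* **H-partition [11], as used in [16].** Given $d$ and $L=O(\log n)$, one can maintain sets $V=Z_1\supseteq\dots\supseteq Z_L$ in polylogarithmic amortized time with the following property for $i<L$. Vertices of $Z_{i+1}$ have at least $d$ neighbours in $Z_i$, and vertices of $Z_i\setminus Z_{i+1}$ have at most $5d$.
* **Random greedy [12].** Inserting or deleting a fixed vertex changes $O(1)$ vertices, in expectation, of the greedy maximal independent set in random order.

We also use near-linear time algorithms for bipartite edge colouring [17] and for $(1-\theta)$-approximate bipartite matching [21], and sorting networks of depth $O(\log^2n)$ [5].

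### 1.3 Roadmap

We set aside a sparse random set of edges and give it a *nominal* colouring. A random greedy process colours almost all other edges. Each defect it leaves is repaired locally, at the price of exchanging the two colours of a few two-coloured random walks, called wires. Sections 2, 3 and 5 construct this part.

Exchanging the colours on an initial segment of a wire creates a defect at a random edge of a dense expander. Defects are therefore spread evenly over that expander, even when the updates are concentrated on a few vertices.

Inside the expander, we remove defects in batches. The holes of each colour move through smaller and smaller random vertex sets, until they are dense enough to be matched with each other. Section 4 builds this structure and Section 7 uses it. Holes can cancel only if both sides of the expander receive equally many of each colour. Section 6 ensures this up to a polylogarithmic error.

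## 2 Pieces, walks and clusters

**Lemma 3.** *We may assume that $G$ is always simple and $q$-regular, and that an update changes $O(1)$ edges.*

*Proof.* Pad the vertex set to $\mathbb Z_{n'}$, with $2q<n'=O(n)$. Give each vertex $q$ numbered slots for its edges. Take two copies $v,v'$ of every vertex and two copies of every edge, and add vertices $x_j,y_j$ for $j\in\mathbb Z_{n'}$. If slot $i$ of $v$ is occupied, add the edge $x_{v+i}y_{v+2i}$. If it is empty, add $vx_{v+i}$ and $v'y_{v+2i}$. ∎

From now on $G$ is this regular graph, and its edges are again stored in numbered slots.

### 2.1 Pieces

**Lemma 4.** *In polylogarithmic amortized time we can maintain vertex-disjoint bipartite subgraphs of $G$, called pieces, with the following properties.*

1. *Each piece is a $\phi/6$-expander of minimum degree at least $q/\Lambda$. It never gains edges, and it retains a $1-\zeta$ fraction of its initial edges.*
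2. *The graph induced by the set $U$ of vertices in no piece has an orientation of out-degree at most $q/16$.*
3. *Vertices enter or leave pieces $\tilde O(n+T/q)$ times.*

*Proof.* Maintain an H-partition of $G[U]$ with $d=q/80$ and $L=\lceil\log n\rceil+2$. If $Z_L$ is empty, orienting edges towards higher levels gives property 2.

Otherwise $|Z_i|\le2|Z_{i+1}|$ for some $i$, so $G[Z_i]$ has $\Omega(q|Z_i|)$ edges. Take a bipartite subgraph with half of these edges, peel it to minimum degree $\Omega(q)$, and decompose it. The parts that have edges become pieces. They have minimum degree $\Omega(\phi q)$ and cover $\Omega(|Z_i|)$ vertices, so the cost is $\tilde O(q)$ per entering vertex. Repeat until $Z_L$ is empty.

Pass deletions inside a piece to the pruning algorithm. When deletions have removed two thirds of the edges at a vertex, delete its remaining edges from the piece as well. This at most triples the number of deletions, and the surviving vertices keep degree $\Omega(\phi^2q)$. Pruned and isolated vertices return to $U$. So does the whole piece once it has lost a $\zeta$ fraction of its edges.

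Each deletion thus accounts for $\tilde O(1/q)$ departures. The number of entries exceeds the number of departures by at most $n$. ∎

We call the two sides of a piece *left* and *right*. The next lemma is essentially from [7].

**Lemma 5.** *The edges of a dynamic multigraph of polynomial size can be kept partitioned into $\phi/6$-expanders, with each node in $O(\log^2n)$ of them. An expander gains no edges after its creation. The amortized time and number of changes are polylogarithmic.*

*Proof.* Keep inserted edges in $O(\log n)$ levels, merged like the digits of a binary counter. Partition each new level by $O(\log n)$ rounds of decomposition. Handle deletions by pruning, and dissolve an expander when its pruning budget is spent. Reinsert all edges released in this way. A deletion causes $O(1/\phi)$ amortized reinsertions. ∎

### 2.2 Walks

Each vertex is the *source* of $N=\sqrt\delta\,q$ independent walks. A walk is determined by a fixed random sequence of slot numbers. While in $U$, it follows these slots. Once it is in a piece $H$, it takes $\ell=\Theta(t\Lambda^2\log n)$ more steps, skipping the slots that do not hold an edge of $H$.

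Order all walks. The *pool* consists of the walks that are paths, share no edge with an earlier walk, and meet earlier walks from the same source only at that source.

**Lemma 6.** *W.h.p. the following hold.*

1. *Each walk has length $O^*(1)$, and each vertex lies on $O^*(N)$ walks. A piece with $h$ vertices receives $O(Nh\log n)$ walks.*
2. *Two vertices $u\ne z$ lie on $O^*(1)$ common walks. Only $O^*(\delta q)$ sources have one walk through $u$ and another through $z$.*
3. *Each vertex is the source of at least $N/2$ pool walks.*

*The pool can be maintained in polylogarithmic amortized time.*

*Proof.* Use the orientation of $G[U]$. For every vector $z$,
$$2\sum_{u\to v}z_uz_v\le\sum_{u\to v}\left(4z_u^2+z_v^2/4\right)\le\tfrac q2\|z\|^2.$$
A walk therefore stays in $U$ for $k$ steps with probability at most $\sqrt n\,2^{-k}$.

Since $G$ is regular, the expected number of walks that enter a piece $H$ at $x$ is $O(N\log n)$. This is $O^*(N)\deg_H(x)/q$, and a bound of this form is preserved by a step in $H$. Every step chooses any given edge with conditional probability at most $\Lambda/q$. Chernoff's bound now gives statements 1 and 2.

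By statement 1, each step conflicts with an earlier walk, or with the walk's own past, with probability $O^*(\sqrt\delta)$. This gives statement 3.

Each slot is read by $O^*(1)$ walks, and changing a walk affects the pool membership of $O^*(1)$ others. A vertex that enters or leaves a piece changes $O(q)$ slots, so Lemma 4 bounds the time. ∎

Divide the last $\ell$ steps of a walk into $\Theta(\log n)$ *zones*, with a large implied constant. Each zone contains $t$ *checkpoint* edges. Checkpoints are at least $\Lambda^2$ steps from each other, from the entry into $H$, and from the end of the walk. By Cheeger's inequality, given the walk up to the previous checkpoint, a checkpoint is uniform on $E(H)$ up to a factor $1\pm n^{-10}$.

The *sign* of a walk is $+$ if its left-to-right steps in $H$ have odd indices, and $-$ otherwise.

### 2.3 Clusters

Define a bipartite multigraph $\mathcal W$. Each pool walk from a vertex $v\in U$ is an edge between $v$ and the node (piece, sign) of the walk. Apply Lemma 5 to $\mathcal W$.

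The *home* of $v\in U$ is an expander that contains the largest number of its edges. We choose it again when that number halves. The *available* walks of $v$ are those in its home. For a vertex in a piece, all its pool walks are available. Every vertex has $\Omega(N/\log^2n)$ available walks.

A *cluster* is a side of a piece, or the set of vertices with a given home. Each change of home is charged to $\tilde\Omega(q)$ changes in the decomposition. We can therefore spend $\tilde O(q)$ time whenever a vertex changes cluster.

Finally, define a bipartite multigraph $\mathcal Q$ with two copies of each cluster. Each edge of $G$ that belongs to no piece joins the first copy of the cluster of one endpoint to the second copy of the cluster of the other. Apply Lemma 5 to $\mathcal Q$.

We call an object *public* if it is determined by the updates and the constructions of this section. No later random choice influences a public object.

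## 3 Wires and switchboards

Each edge independently receives at most one mark, with the probabilities below. A cable edge is *owned* by a random endpoint.

| outer reserve | outer cable | balancing | inner reserve | inner cable | absorber |
|---|---|---|---|---|---|
| $\delta_0$ | $\delta_1$ | $\delta_2$ | $\delta_5$ | $\delta_6$ | $\delta_8$ |

A pool walk is *clean* if it has no marked edge. Pool walks are edge-disjoint, so they are clean independently, each with probability $1-O^*(\delta)$. A clean walk is marked *outer*, *leader* or *inner* with respective probabilities $\delta_3/\sqrt\delta$, $\delta_4/\sqrt\delta$ and $\delta_7/\sqrt\delta$.

In this section colours are *variables*. They receive values in Section 5.

An *$(a,b)$-wire* is a clean walk with nominal colours $a,b,a,\dots$ When it is *switched*, it covers port $b$ instead of port $a$ at its source. Until Section 7 we pretend that switching has no other effect.

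### 3.1 Switchboards

A *cable* at $v$ consists of a cable edge $vw$ owned by $v$, four variables $a_0,\dots,a_3$, and an $(a_i,a_0)$-wire from $w$ for each $i=1,2,3$. The edge has nominal colour $a_0$. It can take colour $a_i$ instead if we switch wire $i$. The set of ports covered at $w$ then stays the same.

Every vertex has an *outer switchboard*, built from outer edges and available outer walks. A vertex of a piece $H$ also has an *inner switchboard*, built from inner edges of $H$ and inner walks. Put $\iota=\delta_0$ in the first case and $\iota=\delta_5$ in the second.

The switchboard at $v$ is a sorting network with $4\iota q$ inputs. Each input, output and link between two comparators has its own variable, and hence its own port at $v$. Each comparator has two cables at $v$, whose variables are those of its four links.

A reserve edge shares one variable with an input at each of its endpoints, and this is its nominal colour. Another $\iota q$ inputs are *spare*. The remaining inputs are idle.

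An input has value 1 if an edge outside the switchboard covers its port. Nominally, these are the inputs of the reserve edges. Run the network on these values. Each comparator uses its cables to cover the ports of its incoming links of value 0 and its outgoing links of value 1. There are exactly two such links. The nominal input values determine the nominal colours of the cables.

**Lemma 7.** *Suppose that the number of inputs of value 1 is the nominal number. Then the switchboard and the edges on its inputs cover the same ports as in the nominal state, each once. Changing one input value changes the state of $O(\log^2n)$ wires.*

*Proof.* A link of value 1 is covered from the preceding layer, and a link of value 0 from the next layer. The only uncovered links are the outputs of value 0, and these depend only on the number of ones. Changing one input changes one value in each layer. ∎

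### 3.2 Balancers

A *balancer* has one variable $c$ and an independent uniform index $i<r=\lceil10\log n\rceil$. It uses the colours $c$ and $c'=c+2^i$, which differ because $q$ is odd. There are two kinds.

* Each balancing edge $uv$ that belongs to no piece is a balancer. A fair coin orders $c,c'$ as $a,b$. The edge has nominal colour $a$, and each endpoint has a $(b,a)$-wire on an available outer walk. *Flipping* the balancer colours $uv$ with $b$ and switches both wires.
* Each leader from a vertex $v\in U$ picks a uniform walk of $v$ in the same expander of $\mathcal W$. It picks again if that walk leaves the expander. If the pick is clean, unmarked and picked by no other leader, the two walks form a *pair*. The leader is a $(c,c')$-wire and its partner is a $(c',c)$-wire. *Flipping* switches both.

Neither kind of flip changes the set of covered ports.

The *support* of a variable is the set of vertices on the edges and wires that can use it. The *geometry* consists of the public objects, the marks, and the choices of edges and walks in this section.

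**Lemma 8.** *The geometry can be maintained in polylogarithmic amortized time so that, w.h.p.:*

1. *the edges and wires of a variable meet only where the construction prescribes;*
2. *supports have size $O^*(1)$, and each vertex lies in $O^*(\delta q)$ supports;*
3. *any two vertices lie together in $O^*(\delta^{3/2}q)$ supports.*

*Proof.* Statement 2 follows from Lemma 6 and the marking probabilities.

Call two vertices close if they lie together in at least $\delta^{3/2}q$ supports. By statement 2, a vertex is close to at most $K$ others. Choose cable edges, and the walks of cables and balancing edges, one at a time. Each time, take an unused one whose new vertices are neither in the supports concerned nor close to a vertex of these supports.

Pool walks from one source are disjoint apart from the source, so this rule excludes at most $K$ choices. The gaps between the $\delta_i$ leave many more than $K$ unused edges and walks of the required kind. This gives statement 1.

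The rule puts two given vertices together in at most $\delta^{3/2}q+O(1)$ supports. Common walks and edges add $O^*(1)$. Pairs add $O^*(\delta q)\cdot O^*(\sqrt\delta)$ by Lemma 6(2). This gives statement 3.

We rebuild a cable or balancer when one of its parts is no longer available. A new or lost reserve edge changes the nominal state of $O(\log^2n)$ cables, and we rebuild these too. ∎

## 4 The absorber of a piece

### 4.1 Data structure

The absorber is sampled when a piece $H$ is created. Let $h$ be the initial number of vertices of $H$. Let $H^*$ consist of its absorber edges, let $m^*$ be their number, and put $\pi(x)=\deg_{H^*}(x)/m^*$. W.h.p. $\pi(x)=(1\pm\delta)\deg_H(x)/|E(H)|$, so $1/\Lambda\le h\pi(x)\le3\Lambda$.

By Lemma 6, outer wires and wires of pairs that end in $H$ number at most $s_{\max}/2$, for some $s_{\max}=O(\delta_4hq\log n)$. For each power of two $\bar s$ between $K_0h$ and $2s_{\max}$, we build eight independent *networks* of capacity $\bar s$.

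**Cells.** A network has $M=\mu/(\kappa\lambda)$ independent *branches*, of depth $R=i_1+\lceil\log(\mu hq/\bar s)\rceil+1$. Each colour independently joins a branch with probability $\kappa$, and receives there a uniform string in $\{0,1\}^R$.

A branch has one *cell* for each binary string $\sigma$ of length $i\le R$. Its palette consists of the colours whose string begins with $\sigma$. Its vertex set $V_\sigma$ contains each $x$ independently with probability $\lambda2^{-i}h\pi(x)$. The *parent* of $V_\sigma$ is the set indexed by $\sigma$ without its last bit. The parent of the root is $V(H)$.

Let $Y,Y'$ be two such sets, with inclusion probabilities $p,p'$. To *sample $Z$ edges from $Y$ to $Y'$*, consider each edge $xy$ of $H^*$ with $x\in Y$ on the left and $y\in Y'$ on the right. Take it with probability $Z/(m^*p(x)p'(y))$. A left vertex $x\in Y$ then has expected degree $Z\pi(x)/p(x)$, and symmetrically on the right.

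Put $Z_i=P\bar s/(\theta^2M2^i)$. For each cell of depth $i$ we sample:

* $Z_i$ *descent edges* from the parent to $V_\sigma$, and $Z_i$ from $V_\sigma$ to the parent;
* $Z_i$ *meeting edges* from $V_\sigma$ to itself;
* $\kappa q\lambda h4^{-i}$ *ladder edges* from $V_\sigma$ to itself.

Since $2^R=O^*(\mu hq/\bar s)$, all sampling probabilities are $O^*(\lambda/\delta)$. An edge sampled more than once belongs to the first graph that sampled it. Its other occurrences are void.

The ladder of a cell has degrees close to $\kappa q2^{-i}$. Split it into $(1+\delta)\kappa q2^{-i}$ matchings, and inject the palette of the cell into the matchings uniformly at random. This gives the nominal colours of the ladder.

**Reservoir.** The descent and meeting edges form the *reservoir* of the network. Its expected size is $\rho=3(R+1)P\bar s/\theta^2$.

The network also has $B=\lambda^{-5}$ *blocks*. A block contains each $x$ independently with probability $\lambda h\pi(x)$. Its palette is a random sequence of $\beta=(1+3\delta)\rho/(\lambda hB)$ distinct colours.

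By the choice of $K_0$ and Chernoff's bound, w.h.p. the following are within a factor $1\pm\delta$ of their means:

* the sizes of the palettes and of the sides of the cells;
* the degrees in each sampled graph, and the reservoir degrees $\rho\pi(x)$;
* the number of blocks that contain any one, two or three given vertices.

The construction takes time $\tilde O(hq)$.

**Lemma 9 (Colouring a reservoir).** *Consider any subgraph of $H$ with degrees at most $(1+\delta)\rho\pi(x)$. In time $\tilde O(\rho)$ we can, w.h.p., properly colour all but $O(\sqrt\delta\rho)$ of its edges with pairs (block, colour of its palette), so that the block contains both endpoints.*

*Proof.* Send each edge to a uniform block containing both endpoints. Let $x$ have degree $d$ and lie in $k$ blocks, and let $z_b$ of its edges go to block $b$. Note that $d/k\le\beta$.

By the intersection estimates, two edges at $x$ choose the same block with probability $(1\pm O(\delta))/k$. Hence
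$$\mathbb E\sum_b(z_b-d/k)^2\le d+O(\delta d^2/k).$$
By Cauchy–Schwarz, the expected excess over $\beta$ at $x$ is $O(\sqrt\delta\rho\pi(x))$. The total excess is concentrated by McDiarmid's inequality. Discard the excess edges, and colour the bipartite graph of each block with $\beta$ colours. ∎

One application of Lemma 9 gives the nominal colours of the reservoir.

Call cells and blocks *units*. A *port of a unit* is a pair of one of its vertices and one of its colours. A port of a block is *contested* if it is a port of another block. A port of a cell is contested if it is a port of any other unit.

An absorber edge is *intact* if it is still in $H$, is not void, has a nominal colour, and has no contested nominal port. Only intact edges keep their nominal colours. Their nominal ports are called *open*.

### 4.2 Properties

Let $X_c$ be the set of vertices that lie in a unit whose palette contains $c$. Let $\mathcal D_H$ consist of the reservoir edges, the ports of blocks, and the ladder edges and ports of cells of depth at least $i_1$. The absorber will leave defects only in $\mathcal D_H$.

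**Lemma 10.** *W.h.p. the following hold.*

1. *Given the palettes, vertices belong to $X_c$ independently, each with probability $O^*(\delta)$. Each vertex lies in $X_c$ for $O^*(\delta q)$ colours.*
2. *$\mathcal D_H$ has at most $\delta_5q/\Lambda^3$ edges and ports at each vertex, and at most that many ports of one colour in each neighbourhood.*
3. *In each network, all but $O(\zeta\rho)$ block ports are open. Fix a colour $c$ and a depth, and consider the cells of $c$ at that depth. All but a $\theta$ fraction of their descent edges and meeting edges are intact. All but a $\theta$ fraction of their vertices have an intact ladder edge of colour $c$.*
4. *Take any set of at most a $\theta$ fraction of the cells of depth $i$ in a network. Only $O(2^i/(\theta\kappa))$ colours lie in more than $2\theta\kappa M$ of them.*

*Proof.* (1, 2) In one network, a fixed port lies in $O(\mu2^{-i}\Lambda)$ cells of depth $i$ and in $O(\rho\Lambda/(hq))$ blocks, in expectation. A single unit has vertex density and palette density $O^*(\lambda)$. Apply Chernoff's bound over the branches and blocks, and then over the vertices of a neighbourhood. For $\mathcal D_H$, the density summed over all networks is at most
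$$(\mu2^{-i_1}+\delta_4\eta^{-20})\log^{O(1)}n=\delta_5\,\eta\log^{O(1)}n,$$
where the exponent does not depend on $C_1$.

(3) The lost edges of $H$ are public, so they form at most a $2\zeta$ fraction of $H^*$. All networks together sample at most a $\zeta$ fraction of $H^*$, since $\delta_8$ is much larger than $\mu$.

Expose the branches one by one. Each sampled graph takes all edges of $H^*$ with equal probability. Given that it takes an edge, another graph of the same branch takes that edge with probability $O^*(\lambda/\delta)$. By the martingale bound, an $O(\zeta)$ fraction of the edges of each kind and depth are lost or void.

By the density estimate in (1), an $O^*(\delta)$ fraction of the ports of each colour in each unit are contested. With Lemma 9, this proves the claim about block ports. It also shows that an $O(\zeta R)$ fraction of the reservoir edges of each depth are not intact.

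In each branch that it joins, $c$ receives a uniform cell of the given depth and a uniform matching of that cell. Chernoff's bound over the branches gives the remaining claims.

(4) Fix the set of cells. Colours exceed the threshold independently, each with probability at most $e^{-\theta\kappa M/3}$. The probability that some $8\cdot2^i/(\theta\kappa)$ colours all exceed it is at most $e^{-2M2^i}$. There are at most $2^{M2^i}$ sets. ∎

## 5 Colouring the remaining edges

### 5.1 The nominal colouring

Each variable draws a list of $\lceil\log n\rceil$ independent uniform colours. It takes the first entry $c$ such that its support avoids $X_c$, and also avoids the support of every other variable with $c$ in its list. For a balancer, an entry $c$ stands for both $c$ and $c'$.

By Lemmas 8 and 10, only $O^*(\delta q)$ colours are forbidden for a variable. So w.h.p. every variable gets a value. A port occurs in $O(\log n)$ lists, so a change of the geometry affects $O^*(1)$ variables.

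The switchboards, reserve edges, balancers and intact absorber edges now form a proper partial colouring, the *nominal colouring*. Fix a colour $c$. Let $I_u$ indicate that it covers $(u,c)$, and let $f_u=O^*(\delta)$ be the fraction of the ports of $u$ that it covers.

**Lemma 11.** *For weights and sets determined by the geometry, the following hold w.h.p.*

1. *Give the variables weights in $[0,O^*(1)]$, of total $W$. The variables with value $c$ have weight $(1\pm O^*(\delta))W/q\pm K$. Those that list $c$ and reject their first entry have weight $O^*(\delta)W/q+K$.*
2. *For weights $a_u\in[0,1]$, we have $|\sum_ua_u(I_u-f_u)|\le O^*(\delta^2)\sum_ua_u+K$.*
3. *For a set $A$ of edges, we have $\sum_{uv\in A}I_uI_v\le O^*(\delta^{3/2})|A|+Kq$.*

*Proof.* (1) First entries are independent and uniform, so it suffices to prove the second claim.

Consider rejections caused by the absorber. Given the absorber, a variable lists $c$ and suffers such a rejection with probability $O^*(\delta)/q$, plus $O(1/q)$ if its support meets $X_c$. For balancers we include the sets $X_{c\pm2^i}$. Each vertex carries weight at most $q$. By Lemma 10(1), the supports that meet these sets have weight $O^*(\delta)W+Kq$. Now apply Chernoff's bound over the lists.

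For rejections caused by other lists, use two-step exposure. The supports of the exposed variables that list $c$ take the role of $X_c$.

(2) Put $a=\sum_ua_u$. It suffices to show that $\sum_ua_uI_u$ is within $O^*(\delta^2)a+K$ of a number independent of $c$. Averaging over $c$ then gives the claim. For the variables this is (1), with $W=O^*(\delta q)a$.

For the absorber, first ignore contests. Fix the sampled graphs and their matchings. Branches and blocks then contribute independently, with laws that are symmetric in the colours. Each contributes at most the weight of its vertex sets, which is $O^*(\lambda)a+K$. Since $\lambda=\delta^4$, Chernoff's bound gives the required accuracy.

It remains to bound the weight lost to contests. Consider a vertex $u$ of a unit whose palette contains $c$. The neighbours of $u$ choose their units and their edge samples independently. So w.h.p. only an $O^*(\delta)$ fraction of the unit's edges at $u$ lead to a contested port of colour $c$. Moreover, the contested ports of colour $c$ have total weight $O^*(\delta^2)a+K$, by Chernoff's bound over the vertices. Each unit containing $c$ independently gives $c$ a uniform matching. The lost weight is therefore $O^*(\delta^2)a+K$.

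(3) If $I_u=1$, then $u\in X_c$, or $u$ lies in the support of a variable that lists $c$. Given the palettes, these events are independent across vertices and variables. Each concerns $O^*(1)$ vertices, and those concerning one vertex have total probability $O^*(\delta)$.

By two-step exposure, edges of $A$ whose endpoints are covered by two different events number $O^*(\delta^2)|A|+Kq$. By Lemma 8(3), edges covered by a single variable number $O^*(\delta^{3/2})|A|+K$. ∎

### 5.2 The base colouring

The edges without a nominal colour are the *base edges*. Let $L(v)$ be the set of colours nominally missing at $v$. By regularity, $v$ has exactly $|L(v)|$ base edges.

**Lemma 12.** *In polylogarithmic expected amortized time we can maintain a partial colouring of the base edges that properly extends the nominal colouring. W.h.p.:*

1. *for weights in $[0,b]$ on edges and ports, of total $W$ and determined by the preceding constructions, the defects have weight $O(\varepsilon)W+Kb$;*
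2. *if a public set $A$ of edges outside the pieces contains $k$ base edges, then $k/q\pm O(\varepsilon)|A|/q\pm K$ of them get colour $c$.*

*Proof.* Let $D=\varepsilon^{-30}$. Each edge $uv$ stores $2D$ distinct random colours. If it is a base edge, it proposes the first $D$ of them that lie in $L(u)\cap L(v)$. A proposal $c$ is a hyperedge $\{uv,(u,c),(v,c)\}$. This hypergraph is linear, and its matchings are proper partial colourings.

Let $b_{uv}$ be the average of $I_uI_v$ over all colours. The edge $uv$ proposes $c$ with probability $D/q$ times
$$\frac{(1-I_u)(1-I_v)}{1-f_u-f_v+b_{uv}}=1-(I_u-f_u)-(I_v-f_v)+O(I_uI_v+b_{uv})+O^*(\delta I_u+\delta I_v+\delta^2).\tag{1}$$

Fix $c\in L(v)$, and sum (1) over the $q(1-f_v)$ base edges at $v$. Split the neighbours of $v$ into those joined by an unmarked edge on no wire, and the $O^*(\delta q)$ others. Lemma 11(2), applied to both sets, gives $\sum_u(I_u-f_u)=\pm O^*(\delta^2q)$. It also shows that every colour is nominally covered at $O^*(\delta q)$ neighbours, so $\sum_ub_{uv}=O^*(\delta^2q)$. The port $(v,c)$ therefore has degree $(1\pm O(\varepsilon))D$.

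Apply Lemma 19 from Appendix A. This gives the update time and statement 1.

For statement 2, sum (1) over the base edges of $A$, which are determined by the geometry. Use Lemma 11(2), with $qa_u$ equal to the degree of $u$ in this set, and use Lemma 11(3). The sum is $k\pm\varepsilon|A|\pm Kq$. Lemma 19(2) finishes the proof. ∎

### 5.3 Repairing a defect

We treat two cases together. In the outer case, $\mathcal D$ is the set of defects of the base colouring. In the inner case, $\mathcal D=\mathcal D_H$. A colour is *spare at $w$* if it is the value of a spare input of the relevant switchboard.

An element of $\mathcal D$ has the following *options*.

* An edge $xy$ can take a colour that is spare at both $x$ and $y$.
* A port $(v,c)$ can be covered by a reserve edge $vw$ such that $c$ is spare at $w$.

The *resources* of an option are the spare inputs and the reserve edge that it uses.

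**Lemma 13.** *W.h.p., in polylogarithmic time per change, we can maintain one option for every element of $\mathcal D$, with pairwise disjoint resources. These options repair any set of defects in $\mathcal D$ that has equally many holes and uncoloured edges at each vertex. Each defect accounts for $O(\log^2n)$ changes of wires.*

*Proof.* **Number of options.** Every element has at least $\iota^2q/(4\Lambda)$ options. For ports this follows from Lemma 11(1). For an edge $xy$, expose everything except the first entries of the spare inputs at $x$ and $y$. In expectation, $(1-O^*(\delta))\iota^2q$ colours are accepted first entries at both vertices. One entry changes this count by $O(1)$, so McDiarmid's inequality applies.

**Competition.** Each of the following counts is at most $\iota^2q/\Lambda^2$:

* for fixed $(w,c)$, the edges $wy\in\mathcal D$ with $c$ spare at $y$;
* for fixed $(w,c)$, the reserve edges $vw$ with $(v,c)\in\mathcal D$;
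* for a fixed reserve edge $vw$, the ports $(v,c)\in\mathcal D$ with $c$ spare at $w$.

In the outer case, each count is $O(\iota q)$ without the restriction to $\mathcal D$, and Lemma 12(1) gains a factor $O(\varepsilon)$. In the inner case, $\mathcal D_H$ is independent of the lists and, given $H^*$, of the other marks. By Lemma 10(2) and Chernoff's bound, each count is $O(\iota\log n)\cdot\iota q/\Lambda^3$.

**Choice.** Each edge of $\mathcal D$ stores $\Lambda\log^2n/\iota^2$ random colours, and each port stores as many random slots. The entries that describe options are its *candidates*. It takes the first candidate that shares no resource with a candidate of another element.

By the three counts, a resource is requested $o(1)$ times in expectation. The options of one element have disjoint resources, so w.h.p. at most half of them are blocked. W.h.p. one of its own entries hits an unblocked option. Only $K$ entries refer to any one port or slot, which bounds the update time.

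**Repair.** Repairing an edge turns on one input at each endpoint. Repairing a hole at $v$ through $vw$ turns off one input at $v$, and exchanges two inputs at $w$. The number of ones at each vertex is unchanged, so Lemma 7 applies. ∎

By regularity, the base colouring has equally many holes and uncoloured edges at each vertex. We repair all of them with the outer switchboards. Under our pretence about wires, every edge is now coloured and every port is covered exactly once.

Let $\psi$ be this assignment, with wire edges and balancers read at their nominal colours.

**Lemma 14.** *For a public set $A$ of edges outside the pieces, w.h.p. $\psi$ gives colour $c$ to $(1\pm O(\delta_1))|A|/q\pm K$ edges of $A$.*

*Proof.* Only $O^*(\sqrt\delta)|A|+K$ edges of $A$ have nominal colours. By Lemmas 11(1) and 12(2), the count before the repairs is $(1\pm O(\varepsilon))|A|/q\pm K$.

The set $A$ contains $O(\delta_1)|A|+K$ outer cable and reserve edges. By Lemma 11(1), only $O(\delta_1)|A|/q+K$ of them have a variable with value $c$.

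It remains to count the options that give colour $c$ to an edge of $A$. Over all edges and ports there are $O^*(\delta^2)|A|+Kq$ such options, by two-step exposure for edges and by Lemma 11(1) for ports. Restricting to defects gains a factor $O(\varepsilon)$ in the first term. An option is a candidate with probability $O^*(\delta^{-2})/q$. So $O^*(\varepsilon)|A|/q+K$ of them are chosen. ∎

## 6 Balancing the colours

### 6.1 Balancing in one expander

Consider nodes $X$ with public weights $\omega(x)\in[n^{-O(1)},n^{O(1)}]$, and put $u(S)=\min\{\omega(S),\omega(X\setminus S)\}$. Each node has a demand $d_x\in\mathbb Z^q$.

Balancers act as arcs. Flipping an arc from $x$ to $y$ adds $\mathbf e_{c'}-\mathbf e_c$ to the demand of $x$, and subtracts it from the demand of $y$.

Assume that, after each update and for each public $A\subseteq X$, the following hold w.h.p.

* **(B1)** For every $S\subseteq X$, at least $q(\Omega(\phi)u(S)-K|S|)$ arcs leave $S$, and the same bound holds for arcs entering $S$.
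* **(B2)** The arcs have at most $q(O(\omega(A))+K)$ ends in $A$.
* **(B3)** There are real vectors $g_x$ with coordinate sum zero and $\|d_x-g_x\|_\infty\le1$, such that $\|\sum_{x\in X}g_x\|_\infty\le K$ and $\|\sum_{x\in A}g_x\|_\infty\le\omega(A)/\Lambda+K$.

**Lemma 15.** *Under these assumptions we can maintain a set of flipped arcs such that all resulting demands have entries of absolute value at most $K$. The amortized time is polylogarithmic per changed arc and per unit change of demand.*

*Proof.* **Reduction to flows.** At each node put $d^0=d_x$, and for $i<r$ put
$$f^i(c)=\lfloor d^i(c)/2\rfloor,\qquad d^{i+1}(c)=d^i(c)-f^i(c)+f^i(c-2^i).$$
By induction, $d^i(c)$ is within $i$ of the average of $d_x(c-j)$ over $0\le j<2^i$. Hence $\|d^r\|_\infty=O(r)$. A unit change of $d_x$ changes each vector $f^i$ by at most one unit.

An arc has *type* $(i,c)$ if its index is $i$ and its first list entry is $c$. It is *usable* if that entry was accepted. Fix a type. Let $y(x)$ be $f_x^i(c)$ minus the net number of flipped arcs of this type that leave $x$. It suffices to keep every $|y(x)|$ polylogarithmic, using only usable arcs.

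**Bounds for all sets.** Let $F$ be an additive set function and let $a\ge1/K$. Suppose $|F(A)|\le a\omega(A)+K$ for single nodes, and for the set $X_0$ of all nodes of weight less than $K/a$. Then every nonempty $S$ satisfies
$$|F(S)|\le2a\,\omega(S)+4K|S|,\qquad |F(X\setminus S)|\le2a\,\omega(X\setminus S)+4K|S|.\tag{2}$$
For the second bound, sum over the nodes outside $S\cup X_0$, add $F(X_0)$, and subtract the nodes of $S\cap X_0$.

We apply (2) to three functions:

* each coordinate of $g$, with $a=1/\Lambda$;
* the number of ends of arcs of our type, with $a=O(1)$;
* the number of ends of unusable arcs of our type, with $a=O^*(\delta)$, by Lemma 11(1).

Types are independent and uniform. So we can also apply Chernoff's bound to (B1), with failure probability $n^{-\Omega(|S|)}$, and take a union bound over all $S$.

Write $\operatorname{out}(S)$ for the number of usable arcs of our type that leave $S$, and $\deg(S)$ for the number of their ends in $S$. For some $\gamma=\Theta(\phi/r)$ and a constant $c_0$, every nonempty $S$ satisfies
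$$\operatorname{out}(S)\ge2\gamma u(S)-K|S|,\qquad \Big|\sum_{x\in S}f^i_x(c)\Big|\le\gamma u(S)+K|S|,$$
$$\deg(S)\le c_0\omega(S)+K|S|,\qquad \deg(X\setminus S)\le c_0\omega(X\setminus S)+K|S|.$$

**Local search.** Fix this $K$, and let $\bar y=4K+\Theta(\log n/\gamma)$ with a large implied constant. We act only while some $|y(x)|\ge\bar y$. By symmetry, suppose $y(x)\ge\bar y$.

For $4K\le k\le\bar y$, put $S_k=\{y\ge k\}$ and $T_k=\{y=k-1\}$. Call an arc *improving* if flipping or unflipping it moves a unit from $S_k$ to a node with $y\le k-2$. Summing $y$ over $S_k$ shows that the number of improving arcs is at least
$$\gamma u(S_k)+(k-2K)|S_k|-c_0\omega(T_k)-K|T_k|.$$

Only $O(\log n/\gamma)$ values of $k$ satisfy $|T_k|>|S_k|$ or $\omega(T_k)>\gamma u(S_k)/(2c_0)$. Indeed, each of them doubles $|S_k|$, or changes the weight of one side by a factor $1\pm\gamma/(2c_0)$.

For any other $k$ there are at least $\gamma u(S_k)/2+K|S_k|$ improving arcs. They account for an $\Omega(\gamma)$ fraction of the arc ends on the side of smaller weight. Keep the nodes in a search tree ordered by $y$. For each $k$, sample $O(\log n/\gamma)$ arc ends on both sides. W.h.p. this finds an improving arc.

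Using that arc decreases $\sum_x\sum_{j=1}^{|y(x)|}\min\{j,\bar y\}$ by at least 1. A unit change of demand, or the loss of an arc, increases this potential by at most $2\bar y$. ∎

### 6.2 Balancing the pieces

The *charge* of an $(a,b)$-wire is $\mathbf e_b-\mathbf e_a$ if it is switched, and zero otherwise. In this subsection we ignore inner wires.

**Lemma 16.** *In polylogarithmic amortized time we can keep the balancers flipped so that the following holds w.h.p. For every piece $H$, the sum of sign times charge over the wires that end in $H$ has all entries at most $K$ in absolute value.*

*Proof.* **The graph $\mathcal Q$.** In each expander of $\mathcal Q$, put $\omega(x)=\delta_2\deg(x)/q$. Let $g_x(c)$ be the number of edges at $x$ with $\psi$-colour $c$, minus $\deg(x)/q$. Obtain $d_x$ by rounding $\deg(x)/q$ down. Negate both vectors at second copies, so that $\sum_xg_x=0$. The rounding changes only once per $q$ deletions at $x$.

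The arcs are the balancing edges, and their coins determine their directions. The marks are independent of $\mathcal Q$. So (B1) and (B2) follow from expansion, Chernoff's bound and a union bound. Lemma 14 gives (B3).

Apply Lemma 15. For every cluster, the edge ends outside the pieces are now equally distributed over the colours, up to an error $K$.

Read wire edges at their nominal colours, and all other edges at their current colours. Every port is covered once. So the total charge of the wires with source $v$ is the all-ones vector minus the vector of colour counts at $v$.

Sum this identity over a cluster contained in $U$. The result is within $K$ of a constant vector. Its coordinates sum to zero, so it is within $K$ of zero.

For a piece, take the sum over its left side minus the sum over its right side. The edges of the piece cancel, and the same conclusion follows. Wires from the left side have sign $+$, and wires from the right side have sign $-$. This settles the wires that start in $H$.

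**The graph $\mathcal W$.** In each expander of $\mathcal W$, let $X$ consist of its (piece, sign) nodes, and put $\omega(x)=\delta_4\deg(x)/(\sqrt\delta q)$. Let $d_x=g_x$ be the total charge of the outer wires among the edges at $x$. The arcs are the pairs, directed from the leader's node to the partner's node.

The outer wires in this expander are exactly those whose source has its home there. Pairs have total charge zero. So $\|\sum_xg_x\|_\infty\le K$ by the first step. By Lemma 11(1), only $O(\delta_3/\delta_4)\omega(A)+K$ outer wires at $A$ use a given colour. This proves (B3).

Suppose that a source $v$ has $k_v$ edges in the expander, of which $s_v$ go to $S$. Place each source on the side of the cut that holds most of its edges. Expansion gives
$$\sum_v\min\{s_v,k_v-s_v\}\ge\tfrac\phi6\min\{\operatorname{vol}(S),\operatorname{vol}(X\setminus S)\}.$$
The source $v$ supplies $\Omega(\delta_4/\sqrt\delta)\,s_v(k_v-s_v)/k_v$ arcs in each direction, in expectation. Different sources contribute independently, and each contributes at most $q$ arcs. Chernoff's bound and a union bound give (B1) and (B2).

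By Lemma 15, each (piece, sign) node has charge at most $K$ in each of its $O(\log^2n)$ expanders. This settles the wires that start in $U$. ∎

## 7 Switching the wires and full algorithm

We now drop the pretence about wires. Fix a piece $H$.

A wire that ends in $H$ carries some number $k$ of *cuts*, one in each of its last $k$ zones. The newest cut is the one nearest to the source. A cut removes a checkpoint edge from the wire. Every other edge of the wire exchanges the two colours if an odd number of cuts lie beyond it. The wire is thus switched exactly when $k$ is odd.

A cut leaves one uncoloured edge, one left hole and one right hole. The colours of these holes depend neither on the checkpoint nor on newer cuts. For a single cut on an $(a,b)$-wire of sign $+$, the left hole has colour $b$ and the right hole has colour $a$. For sign $-$ they are reversed.

A cut is *pending* if no checkpoint is currently chosen for it. A *job* deals with at least half of the pending cuts.

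### 7.1 Resolving a batch of cuts

**Lemma 17.** *W.h.p. the following holds simultaneously for all possible sets of $s$ pending cuts. Each job takes time $\tilde O(s)$ and succeeds w.h.p. over its own random bits.*

1. *(Parking job.) If $s\le2K_0h$, we can choose checkpoints for $s/2$ of the cuts so that the cut edges have maximum degree $O(\Lambda K_0)$.*
2. *(Absorbing job.) Suppose that $K_0h<s\le s_{\max}$, and that in each colour the numbers of left and right holes differ by at most $K$. Take an unused network with $\bar s/2<s\le\bar s$. Then we can colour the edges and cover the holes of $s/2$ cuts, leaving $O(\eta s)$ defects, all in $\mathcal D_H$. The resolved cuts form chains of $O(\log n/\eta)$ cuts. Any one chain can be undone, which makes its cuts pending and changes $O(\log^2n/\eta)$ defects in $\mathcal D_H$.*

*Proof.* A job makes up to $t$ attempts. Attempt $j$ puts every cut at the $j$-th checkpoint of its zone. We first analyse a fixed input with independent uniform checkpoints. We remove this assumption at the end.

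**Parking.** Accept the cuts one by one, unless an endpoint already has $100\Lambda K_0$ accepted cuts. At most $h/(25\Lambda)$ vertices are full, so each cut is refused with probability at most $1/7$. The attempt fails with probability $e^{-\Omega(s)}$.

**Trails.** For an absorbing job, let $m_c$ be the number of holes of colour $c$. By Lemma 11(1), only $O(\delta_5h\log^2n)$ wires that end in $H$ use $c$. Each has $O(\log n)$ cuts, so $m_c\le\theta\mu h$.

View each cut as an arc from its left colour to its right colour. The balance assumption lets us partition these arcs into at most $qK$ trails. Break each junction between consecutive arcs independently with probability $\eta$. W.h.p. the new trails have length $O(\log n/\eta)$.

Discard each new trail that contains an end of an original trail, or a colour with $m_c<\theta s/q$. Since $qK\le\theta s$, this discards $o(s)$ cuts.

The left hole of the first cut of a trail and the right hole of its last cut are *terminal*. W.h.p. each remaining colour has at most $2\eta m_c$ terminal holes. The *position* of a cut is its index in its trail. These preparations are shared by all attempts.

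**Routes.** Put $N_i=\mu h2^{-i}$. Up to a factor $1\pm O(\delta)$, this is the number of vertices on one side of the cells of a colour at depth $i$, counted with multiplicity. Let $j_c$ be the largest $i$ with $m_c\le\theta N_i$. Then $0\le j_c\le R-i_1$.

Each hole of colour $c$ picks a uniform branch containing $c$. For $i=0,1,\dots$, it follows a uniform descent edge into the cell of $c$ at depth $i$, and then the ladder edge of colour $c$ of that cell. It stops at depth $j_c$, or at depth $j_c+i_1$ if it is terminal. A route ends on the side where it began.

A route fails if it needs an edge that is missing or not intact. A cut is *bad* if one of its routes fails or shares an edge with another route.

A hole starts at $x$ with probability at most $(1+3\zeta)\pi(x)$, and all sampled graphs have nearly their expected degrees. By induction on $i$, a route uses a given descent edge with probability at most $(1+\theta)/(\kappa MZ_i)$. It reaches a given vertex of a given cell with probability at most $(1+\theta)/N_i$. By Lemma 10(3), it fails with probability $O(R\theta)$.

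At the end of its route, each nonterminal right hole also picks $P$ distinct meeting edges uniformly at random.

**Collisions.** Consider a descent or meeting edge of a cell of depth $i$. The expected number of times it is picked is at most $2P\sum_cm_c/(\kappa MZ_i)$, where the sum is over the palette of the cell. The average of this bound over the cells of depth $i$ is at most $6\theta^2$. So it exceeds $6\theta$ in at most a $\theta$ fraction of them.

Apply Lemma 10(4) to these cells. An exceptional colour whose routes reach depth $i$ has $m_c\le\theta\mu h2^{i_1-i}$. Over all depths, such colours have $O(R\mu h2^{i_1}/\kappa)\le\theta s$ holes, and we count all of these as lost. Any other route collides on a descent edge with probability $O(R\theta)$.

A ladder edge of colour $c$ and depth at most $j_c$ is used $O(\theta)$ times in expectation. At depth $j_c+k$ only terminal holes remain, and the expectation is $O(\eta\theta2^k)$. Summed over $k\le i_1$, this is $O(\log^{-3}n)$. The expected number of bad cuts is therefore
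$$O(R\theta s)+O(\eta s/\log^3n)=O(\eta s/\log^3n).$$

**Meeting.** For a colour $c$ and a position $p$, consider the nonterminal right holes of colour $c$ at position $p$, and the left holes of colour $c$ at position $p+1$. Both sets have the same size $m$, and they belong to different cuts. Classes with $m<\eta^4m_c$ contain $O(\theta s\log n)$ holes in total, and we count these as lost.

Call a picked meeting edge *good* if it is intact and no other cut of equal or smaller position picked it. An edge is good for at most one cut. In each class, join a right hole to a left hole if one of its good edges leads to the end of the left hole's route, in the same cell.

For a colour that is not exceptional, a pick is good with probability $1-O(R\theta)$. Its outcome is independent of the cuts at position $p+1$. The endpoint of a good pick and the end of a left route both have total mass $1-O(R\theta)$, and both have point masses at most $(1+\theta)/N_{j_c}$. They therefore coincide with probability at least $(1-O(R\theta))/N_{j_c}$.

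So the class graph has at least $(1-O(R\theta))Pm^2/N_{j_c}$ edges in expectation. Since $Pm/N_{j_c}\ge\eta^{-7}/2$, its maximum degree is w.h.p. at most $(1+3\theta)Pm/N_{j_c}$. By Kőnig's theorem, its maximum matching has expected size $(1-O(R\theta))m$.

Let $Y$ be the number of bad cuts plus the number of nonterminal holes missed by maximum matchings in the classes. We have shown $\mathbb EY=O(\eta s/\log^3n)$. The random choices of one cut change $Y$ by $O(P+R)$. By McDiarmid's inequality,
$$\Pr[Y>\eta s/\log^2n]\le\exp(-\eta^{31}s).$$

Compute $(1-\theta)$-approximate matchings. They link the cuts into sequences of increasing position, and hence of length $O(\log n/\eta)$. A *chain* is such a sequence with terminal holes at both ends and no bad cut. If $Y\le\eta s/\log^2n$, all but $o(s)$ cuts lie in chains.

**Recolouring.** For every chain, give its descent edges and matched meeting edges the colours of their holes, and uncolour its ladder edges. This covers all its nonterminal holes. A terminal hole moves to the end of its route. We leave that hole, and the last ladder edge of that route, as defects. Both lie in $\mathcal D_H$.

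Call the cut edges and the other ladder edges of the chains *guests*. Take the intact reservoir, remove the edges that were just recoloured, and add the guests. The routes alternate between these two kinds of edges, so no degree increases.

Colour this graph by Lemma 9, and uncolour every edge that received a block port which is not open. By Lemma 10(3), only $O(\zeta\rho)\le\theta s$ edges remain uncoloured. Counting edge ends shows that $O(\eta s)$ open block ports are holes.

To undo a chain, uncolour its descent and meeting edges, return its ladder edges to their nominal colours, and make its cuts pending. The only new defects are reservoir edges and block ports, and there are $O(R\log n/\eta)$ of them.

Undo every chain that has an uncoloured guest. This affects $o(s)$ cuts and creates $O(\eta s)$ defects. All remaining defects lie in $\mathcal D_H$.

**All inputs at once.** An input, together with its trails, is described by a list of walks, zones and colours. There are $n^{O(s)}$ such lists.

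Condition on the absorber and on the pieces that the walks enter. For a fixed list, the joint law of its checkpoints is within a factor 2 of independent uniform edges. Since $t=\eta^{-32}$, all attempts fail with probability at most $2e^{-s/\eta}$. Markov's inequality and a union bound over all lists complete the proof. In particular, the input may depend arbitrarily on the walks. ∎

### 7.2 The stack of jobs

The jobs of $H$ are kept on a stack. The *size* $s_J$ of a job is the number of pending cuts when it was pushed. Popping a job makes its cuts pending and returns its network to the nominal colouring.

To *toggle* a wire, we remove its newest cut if that cut is pending. Otherwise we add a new pending cut.

A clock ticks at every toggle, and once for every cut released by undoing a chain of a job on the stack. Popping does not itself cause ticks. A job $J$ *expires* when more than $s_J$ ticks have passed since it was pushed.

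The earlier stages affect $H$ in three ways.

* When the required state of a wire changes, we toggle it.
* When a wire is removed or its variables change, we undo the chains that contain its cuts, and then delete those cuts.
* When an intact absorber edge leaves $H$, we undo any chain that uses it. We also free its two nominal ports. If a guest covers one of them, we undo the guest's chain. If a reservoir edge covers one of them, we uncolour that edge.

Each event causes polylogarithmically many ticks and changes of defects. The absorber leaves equally many holes and uncoloured edges at each vertex, because it starts with equally many edges and ports there, and each cut adds one of each. So the inner switchboards can repair its defects by Lemma 13.

After each update we run the following procedure on every affected piece.

```
Algorithm 1: Settle(H)
loop
    repair the current defects of the absorber with the inner switchboards
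    toggle every wire whose required state has changed
    while the two newest cuts of some wire are pending, delete both
    if some job has expired then
        pop it and all jobs above it
    else if no cut is pending then
        return
    else if at most K0·h cuts are pending, or a parking job is on the stack then
        push a parking job
    else
        push an absorbing job
```

**Lemma 18.** *W.h.p., Algorithm 1 is well defined and takes polylogarithmic amortized time per event. When it returns, the only uncoloured edges of $H$ are the parked cut edges. They have maximum degree $O(\Lambda K_0\log n)$.*

*Proof.* **Depth.** While $J$ has not expired, the cuts that are pending or held by jobs at or above $J$ number at most $2s_J$. Take the lowest job with size in $(\bar s/2,\bar s]$. Each job in that range on the stack took more than $\bar s/4$ cuts from a total supply of at most $2\bar s$. So there are fewer than eight such jobs.

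A network is therefore always free when needed, and the stack has depth $O(\log n)$. This also gives the degree bound.

**Zones.** The cuts of a wire that were created after the top job was pushed are pending, and they are its newest cuts. After the deletions, at most one of them remains. By induction, the number of cuts on a wire is at most one more than the maximum depth of the stack. So there are enough zones.

**Sizes.** A job above a parking job has size at most $2K_0h$. When the stack is empty, the absorber has no defects, so no inner wire is switched. The bottom job thus has size at most $s_{\max}/2$, and all jobs have size at most $s_{\max}$.

**Balance.** When we push an absorbing job, no cut is parked. Place the pending cuts at arbitrary checkpoints. Their holes are then the only holes in $H$.

Compare this colouring with the one that has an empty stack, nominal inner switchboards, and one cut on each other switched wire. In $H$, the two colourings differ only on edges of $H$, and each such edge covers one port on each side. So in every colour they have the same difference between left and right holes. In the second colouring, this difference is the sum in Lemma 16. Thus Lemma 17 applies.

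**Time.** When $J$ expires, the popped jobs have total size $O(s_J)$. Charge this to the more than $s_J$ ticks since $J$ was pushed. Each tick is charged $O(\log n)$ times. The jobs still on the stack have total size at most twice the number of ticks. So after $k$ ticks, all jobs ever pushed have total size $O(k\log n)$.

A job creates $O(\eta s_J)$ defects, and each is removed at most once. By Lemma 13, they cause $O(\eta s_J\log^2n)$ toggles. The jobs therefore cause $O(\eta k\log^3n)\le k/2$ of the ticks. At least half of the ticks come from events. This proves both termination and the time bound. ∎

### 7.3 Full algorithm

*Proof of Theorem 1.* After an update we bring the following up to date, in order:

1. the regular graph, pieces, walks and clusters (Section 2);
2. the geometry and the absorbers of new pieces (Sections 3 and 4);
3. the nominal colouring, the base colouring and the options (Section 5);
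4. the balancers (Section 6);
5. the stacks of the affected pieces (Section 7.2).

No stage influences an earlier one. Each takes polylogarithmic expected amortized time per change in the earlier stages. The number of stages is constant, and initialisation takes time $\tilde O(nq)$. The total time is therefore $\tilde O(n\Delta+T)$.

By Lemma 18, the result is a proper $q$-colouring of all edges outside a subgraph of polylogarithmic degree. We maintain a greedy colouring of that subgraph with a separate palette [8]. This uses $\Delta+\operatorname{poly}(\log n)$ colours in total.

Finally, we rebuild everything with fresh randomness after every $n^2$ updates. We also rebuild if a required choice does not exist, a job fails, or $n^{10}$ steps have been spent since the last rebuild. The periodic rebuilds add $\tilde O(1)$ per update. The others are so unlikely that their expected cost is negligible. The colouring returned after each update is thus always proper and within the stated palette. ∎

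## 8 Conclusion

Polylogarithmic update time is compatible with a palette that exceeds Vizing's bound by only a polylogarithmic term. This answers the question of [16] for all simple graphs, whatever their arboricity.

Our exponents are large, and we have not tried to reduce them. The algorithm needs a fixed degree bound and an oblivious adversary, and its time bound is amortized. It would be interesting to remove these restrictions.

We do not reach $\Delta+1$ colours. Our extra colours pay for the small batches that are parked, and for the imbalance that Lemma 16 allows. Removing them would require exact control of parity in small dense parts of the graph.

## References

1. J. Aspnes, M. Herlihy, N. Shavit. Counting networks. *J. ACM*, 1994.
2. S. Assadi. Faster Vizing and near-Vizing edge coloring algorithms. SODA 2025.
3. S. Assadi, S. Behnezhad, S. Bhattacharya, M. Costa, S. Solomon, T. Zhang. Vizing's theorem in near-linear time. STOC 2025.
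4. B. Barber, D. Kühn, A. Lo, D. Osthus. Edge-decompositions of graphs with high minimum degree. *Adv. Math.*, 2016.
5. K. Batcher. Sorting networks and their applications. AFIPS 1968.
6. J. Bentley, J. Saxe. Decomposable searching problems I. *J. Algorithms*, 1980.
7. A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford, H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. arXiv:2004.08432.
8. S. Bhattacharya, D. Chakrabarty, M. Henzinger, D. Nanongkai. Dynamic algorithms for graph coloring. SODA 2018.
9. S. Bhattacharya, M. Costa, N. Panski, S. Solomon. Arboricity-dependent algorithms for edge coloring. arXiv:2311.08367.
10. S. Bhattacharya, M. Costa, N. Panski, S. Solomon. Nibbling at long cycles: dynamic (and static) edge coloring in optimal time. arXiv:2311.03267.
11. S. Bhattacharya, M. Henzinger, D. Nanongkai, C. Tsourakakis. Space- and time-efficient algorithm for maintaining dense subgraphs on one-pass dynamic streams. STOC 2015.
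12. K. Censor-Hillel, E. Haramaty, Z. Karnin. Optimal dynamic distributed MIS. arXiv:1507.04330.
13. Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto. The complexity of distributed edge coloring with small palettes. SODA 2018.
14. A. B. G. Christiansen. The power of multi-step Vizing chains. STOC 2023.
15. A. B. G. Christiansen. Deterministic dynamic edge colouring. arXiv:2402.13139.
16. A. B. G. Christiansen, E. Rotenberg, J. Vlieghe. Sparsity-parameterised dynamic edge colouring. arXiv:2311.10616.
17. R. Cole, K. Ost, S. Schirra. Edge-coloring bipartite multigraphs in $O(E\log D)$ time. *Combinatorica*, 2001.
18. R. Duan, H. He, T. Zhang. Dynamic edge coloring with improved approximation. SODA 2019.
19. M. Ghaffari, S. Peng. Constant-time dynamic edge coloring via dynamic splitting and LLL. arXiv:2611.06611.
20. A. Gupta, V. Gurunathan, R. Krishnaswamy, A. Kumar, S. Singla. Online discrepancy with recourse for vectors and graphs. SODA 2022.
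21. J. Hopcroft, R. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. *SIAM J. Comput.*, 1973.
22. D. Kühn, J. Lapinskas, D. Osthus, V. Patel. Proof of a conjecture of Thomassen on Hamilton cycles in highly connected tournaments. *Proc. LMS*, 2014.
23. R. Montgomery. Spanning trees in random graphs. *Adv. Math.*, 2019.
24. C. G. Plaxton, R. Rajaraman, A. Richa. Accessing nearby copies of replicated objects in a distributed environment. SPAA 1997.
25. V. Rödl. On a packing and covering problem. *European J. Combin.*, 1985.
26. Y. Sadeh, H. Kaplan. Beyond Vizing chains: improved recourse in dynamic edge coloring. arXiv:2602.09497.
27. T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. arXiv:1812.08958.
28. J. Spencer. Asymptotic packing via a branching process. *Random Structures Algorithms*, 1995.
29. V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz*, 1964.

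## A Random greedy matching

This is the usual nibble analysis [25, 28], in the form needed for Lemma 12.

**Lemma 19.** *Let $D=\varepsilon^{-30}$. Consider an obliviously changing linear 3-uniform hypergraph whose degrees are $(1\pm O(\varepsilon))D$ after each batch of changes. In polylogarithmic expected time per change we can maintain a matching such that, w.h.p.:*

1. *for fixed node weights in $[0,b]$ of total $W$, the unmatched nodes have weight $O(\varepsilon)W+Kb$;*
2. *a fixed set of $k$ hyperedges has $(1\pm O(\varepsilon))k/D\pm K$ members in the matching.*

*Proof.* **Regularisation.** Let $D'=(1+O(\varepsilon))D$ be an odd upper bound on the degrees. Take $3D'$ copies of the hypergraph, indexed by $\{0,1,2\}\times\mathbb Z_{D'}$. For each node $x$, each $j\in\mathbb Z_{D'}$ and each $0\le k<D'-\deg(x)$, add the dummy hyperedge
$$\{x_{0,j},\,x_{1,j+k},\,x_{2,j+2k}\}.$$
The result is linear and $D'$-regular.

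**The process.** Give each hyperedge an exponential time of rate $1/D'$. Put $p(\tau)=(1+2\tau)^{-1/2}$. Run the greedy matching process until the time $\tau_1$ at which $p=\varepsilon$. Output the real hyperedges chosen in one fixed copy.

By [12], a change alters $O(1)$ chosen hyperedges in expectation. Re-examining their neighbours in time order takes polylogarithmic time.

**Tracking a statistic.** Consider a weighted family of node sets of one size $a\le3$, each contained in a hyperedge. Assume that the sets containing any one node have total weight at most $b$. Let $X(\tau)$ be the weight of the sets whose nodes are all unmatched.

One example is $Y_x$. It gives weight $1/D'$ to each pair that forms a hyperedge with $x$. Put $z=\max_x|Y_x/p^2-1|$, and stop the process if $z$ reaches $1/2$.

An unmatched set $S$ is hit at rate $\sum_{x\in S}Y_x-O(1/D')$. Since $p'=-p^3$, the relative drift of $X/p^a$ is at most $azp^2+O(1/D')$ in absolute value.

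The martingale part of $X/p^a$ has jumps $O(b\varepsilon^{-3})$ and predictable variation $O(\varepsilon^{-8}bX(0))$. By Freedman's inequality, w.h.p. it stays within
$$O\Big(\varepsilon^{-4}\big(\sqrt{bX(0)\log n}+b\log n\big)\Big).$$

For $Y_x$ this gives $z(\tau)\le\varepsilon^{10}+\int_0^\tau3zp^2$. We have $\int_0^{\tau_1}p^2=\ln(1/\varepsilon)$, so Grönwall's inequality yields $z\le\varepsilon^7$. The process is therefore never stopped, and every fixed family satisfies
$$X(\tau)=p^a\big((1\pm\varepsilon)X(0)\pm Kb\big).$$

**Conclusion.** For $a=3$, weight is selected at rate $X/D'$, and $\int_0^{\tau_1}p^3=1-\varepsilon$. A second application of Freedman's inequality shows that the selected weight is $(1\pm O(\varepsilon))X(0)/D'\pm Kb$. This proves statement 2.

For statement 1, the case $a=1$ bounds the weight of the nodes that stay unmatched. Each node lies in $O(\varepsilon D)$ dummy hyperedges, so the case $a=3$ bounds the weight of the nodes matched by a dummy. ∎
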